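# Property Gamma and the classification of Cartan subalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be any separable II₁ factor. We prove that unitary conjugacy of the Cartan subalgebras of $M$ fails to be classifiable by countable structures if and only if it is not smooth and $M$ has property Gamma. In that case the summable equivalence relation $E_2$ Borel reduces to it. In every other case it is essentially countable. This turns Spaas's non-classification theorem for certain tensor products into a characterization valid for all separable II₁ factors. We also construct full factors whose Cartan subalgebras can be listed completely. For every $n\ge2$, one of them has exactly $n$ Cartan subalgebras up to unitary conjugacy, which solves a problem of Popa.

## 1. Introduction

All II₁ factors have separable predual. We write $\operatorname{Cartan}(M)$ for the standard Borel space of Cartan subalgebras of $M$, and $\sim_M$ or $\sim$ for unitary conjugacy on it.

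An equivalence relation is *smooth* if it Borel reduces to equality on $\mathbb R$. It is *essentially countable* if it Borel reduces to a Borel equivalence relation with countable classes. Smooth relations are essentially countable, and essentially countable relations are classifiable by countable structures. Eventual equality $E_0$ on $\{0,1\}^{\mathbb N}$ has countable classes and is not smooth. The relation
$$\sigma\,E_2\,\rho\iff\sum_{k:\ \sigma_k\ne\rho_k}\frac1k<\infty$$
is not classifiable by countable structures [Hj, Kan].

### Previous results

Speelman and Vaes [SV] proved that $\sim_M$ is Borel and gave examples where it is not smooth. The main theorem of Spaas [Sp] is the following.

> If $\Gamma\curvearrowright X$ is a free ergodic pmp action that is not strongly ergodic, and $\sim_N$ is not smooth, then the Cartan subalgebras of $(L^\infty(X)\rtimes\Gamma)\bar\otimes N$ up to unitary conjugacy are not classifiable by countable structures.

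For such actions of relatively strongly solid groups and arbitrary $N$, he showed that the relation is either smooth or not classifiable. He also proved non-classifiability for McDuff factors with a Cartan subalgebra. To my knowledge these are the strongest previous non-classification results for $\sim_M$.

At the other end, many factors have a unique Cartan subalgebra up to unitary conjugacy [OP, PV]. Popa [Po3] asked for factors with exactly $n\geq2$ conjugacy classes. Krogager and Vaes [KV] constructed factors with exactly $2^n$ classes of *group measure space* Cartan subalgebras. Both [KV] and [Sp] note that no description of all Cartan subalgebras was available in any case where uniqueness fails, and I know of no later one.

### New results

**Theorem 1.** *Let $M$ be a separable II₁ factor.*

1. *If $M$ is full, then $\sim_M$ is essentially countable.*
2. *If $M$ has property Gamma and $\sim_M$ is not smooth, then $E_2\le_B\ \sim_M$.*
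3. *If $M$ has a Cartan subalgebra $A$ and a central sequence $(x_n)$ with $\|x_n-E_A(x_n)\|_2\not\to0$, then $E_2\le_B\ \sim_M$.*

*Consequently, the following are equivalent:*

- *$\sim_M$ is not classifiable by countable structures;*
- *$\sim_M$ is not essentially countable;*
- *$E_2\le_B\ \sim_M$;*
- *$M$ has property Gamma and $\sim_M$ is not smooth.*

**Corollary 2.** *Let $P,N$ be II₁ factors such that $P$ has a Cartan subalgebra and $\sim_N$ is not smooth. Then $\sim_{P\bar\otimes N}$ is not classifiable by countable structures if and only if $P$ or $N$ has property Gamma.*

The crossed product in Spaas's theorem has property Gamma, so Corollary 2 contains that theorem. Theorem 1(2) extends his dichotomy to all factors with property Gamma. Theorem 1(3) contains his result on McDuff factors, since these have noncommuting central sequences.

Theorem 1(3) also applies to the factors $L^\infty(K^G)\rtimes(G\times\Lambda)$ of [SV], where $\Lambda$ is dense in an infinite compact abelian group $K$. Indeed, if $0\ne\lambda_n\to0$, then $(u_{\lambda_n})$ is central and orthogonal to $L^\infty(K^G)$. So the factors that Spaas uses as $N$ already have non-classifiable Cartan subalgebras, before any tensoring.

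Our second theorem provides examples on the classifiable side. Write $z=^*z'$ if two functions differ at only finitely many points.

**Theorem 3.** *Let $n\ge2$, let $I$ be a countably infinite set, and let $\Sigma$ be a finite, possibly empty, set of permutations of $I$. Put*
$$Y=\{z\in\{0,\dots,n-1\}^I:\ z\circ\varsigma=^*z\text{ for all }\varsigma\in\Sigma\}.$$
*There are a full II₁ factor $M$ and a Borel family $(A_z)_{z\in Y}$ in $\operatorname{Cartan}(M)$ such that every Cartan subalgebra of $M$ is unitarily conjugate to some $A_z$, and $A_z\sim A_{z'}$ if and only if $z=^*z'$. Moreover, $\sim_M$ is Borel bireducible with $(Y,=^*)$.*

*In particular, there are full II₁ factors for which $\sim_M$:*

- *has exactly $n$ classes;*
- *has exactly $\aleph_0$ classes;*
- *is bireducible with equality on $\mathbb R$;*
- *is bireducible with $E_0$.*

The last example shows that property Gamma cannot be dropped from Theorem 1(2). Take it as $N$, and let $P$ come from a free strongly ergodic action of $\mathbb F_2$, so that $P$ is full [Ch]. Corollary 2 then shows that Spaas's theorem is false without its hypothesis on strong ergodicity.

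### Sources of the methods

Popa's conjugacy criterion is used throughout. The use of dominant matrix coefficients in Section 3 is in the spirit of [PSS]. Section 5 combines a Glimm–Effros type argument with an intrinsic version of Spaas's idea of changing a Cartan subalgebra over almost invariant sets. Proposition 6.2 rests on the idea behind Powers's criterion for quasi-equivalence of states [Pow]. Lupini [Lu] has proved an analogue of that proposition for property (T) actions and irreducible representations of nuclear C\*-algebras, also using square roots of densities. Section 7 adapts Spaas's structure theorem to a product twisted by a cocycle. Related compact group constructions appear in [CJ, SV].

## 2. Preliminaries

### 2.1. Standard facts

We write $\mathcal N(A)$ for the unitary normalizer of $A$. Distances are taken in $\|\cdot\|_2$, and central sequences are bounded in operator norm. If $A$ is maximal abelian (a masa), then $E_A(x)$ lies in the closed convex hull of $\{axa^*:a\in\mathcal U(A)\}$. If $A$ is Cartan, then $E_A$ preserves central sequences, because it commutes with $\operatorname{Ad}v$ for $v\in\mathcal N(A)$.

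**(F1)** If $(x_n)$ is central, then $\tau(yx_n)-\tau(y)\tau(x_n)\to0$ for all $y$. The factor is *full* if $\|x_n-\tau(x_n)\|_2\to0$ for every central sequence. Otherwise it has *property Gamma*, and then it has central sequences of projections of any prescribed trace [Co1]. A tensor product of two II₁ factors is full if and only if both are full [Co2].

**(F2)** [Po1, Theorem A.1; Po2, Theorem 2.1 and Corollary 2.3] Let $A\not\sim B$ be Cartan subalgebras of $M$, and let $\mathcal G\subset\mathcal U(A)$ be a group generating $A$. Then there are $a_n\in\mathcal G$ with $\|E_B(xa_ny)\|_2\to0$ for all $x,y\in M$.

**(F3)** [SV, Proposition 12 and its proof] The maps $A\mapsto E_A(x)$ generate the standard Borel structure of $\operatorname{Cartan}(M)$. The relation $\sim_M$ is Borel, and so is $\{A:\mathcal N(A)\cap O\neq\emptyset\}$ for every open $O\subset\mathcal U(M)$.

**(F4)** (Kechris; see [Kan, Lemma 7.6.1]) A Borel equivalence relation is essentially countable if some Borel map into a standard Borel space sends each class to a countable set and distinct classes to disjoint sets.

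### 2.2. The overlap of two Cartan subalgebras

Let $A=L^\infty(X,\mu)$ be Cartan in $M$, with associated equivalence relation $\mathcal R$ and its usual measure. By Feldman and Moore [FM], there is a unitary $x\mapsto\hat x$ from $L^2(M)$ onto $L^2(\mathcal R)$ with the following properties.

- We have $|\hat x|\le\|x\|$, $|\widehat{x^*}(s,t)|=|\hat x(t,s)|$, and $\widehat{axb}(s,t)=a(s)\hat x(s,t)b(t)$ for $a,b\in A$.
- We have $E_A(x)(t)=\hat x(t,t)$ and $E_A(x^*y)(t)=\sum_s\overline{\hat x(s,t)}\hat y(s,t)$. In particular, the rows and columns of the kernel of a unitary are unit vectors.
- Left or right multiplication by $v\in\mathcal N(A)$ acts on kernels by a measure preserving transformation of $\mathcal R$, followed by multiplication by a function of modulus one.
- $\mathcal R$ is a countable union of graphs of normalizers $v$. The $L^2$-norm of $\hat x$ on the graph of $v$ is $\|E_A(v^*x)\|_2$.
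- A measurable function bounded by $1$, with at most one nonzero entry in each row and column, is the kernel of a contraction in $M$.

Also, every partial isometry normalizing $A$ extends to an element of $\mathcal N(A)$.

Define
$$q_A(x)=\int_{\mathcal R}|\hat x|^4 .$$
Then $q_A^{1/4}$ is a norm on $M$, invariant under adjoints and under left and right multiplication by $\mathcal N(A)$. Moreover,
$$|\tau(x)|^4\le q_A(x)\le\|x\|^4,\qquad |q_A(x)-q_A(y)|\le4\|x-y\|_2\ \text{ if }\|x\|,\|y\|\le1. \tag{2.1}$$
For $a\in A$ we have $q_A(xa)=\tau(b_x|a|^4)$, where $b_x(t)=\sum_s|\hat x(s,t)|^4$ is bounded. Hence (F1) gives, for each central sequence $(a_n)$ of $M$ lying in $A$,
$$q_A(xa_n)=q_A(x)\,\tau(|a_n|^4)+o(1). \tag{2.2}$$

For Cartan subalgebras $A,B$, put
$$\kappa(A,B)=\inf\Big\{\frac1{r^2}\sum_{i,j=1}^r\|E_B(a_i^*a_j)\|_2^2:\ r\ge1,\ a_1,\dots,a_r\in\mathcal U(A)\Big\}.$$
This is invariant under simultaneous conjugation of $A$ and $B$. The *weak topology* on subalgebras will mean pointwise $\|\cdot\|_2$-convergence of the conditional expectations.

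**Lemma 2.1.** *The function $\kappa$ is jointly upper semicontinuous for the weak topology. We have $\kappa(uAu^*,vAv^*)=q_A(u^*v)$ for all unitaries $u,v$. Finally, $\kappa(A,B)>0$ if and only if $A\sim B$.*

*Proof.* Every unitary of $A$ has the form $\exp(iE_A(h))$ with $h=h^*\in M$. So $\kappa$ is an infimum of continuous functions indexed by tuples $(h_1,\dots,h_r)$.

Let $B=uAu^*$ and $p_t(s)=|\hat u(s,t)|^2$. For $a\in A$ we have $\|E_B(a)\|_2=\|E_A(u^*au)\|_2$ and $E_A(u^*au)(t)=\sum_sa(s)p_t(s)$. Therefore
$$\frac1{r^2}\sum_{i,j}\|E_B(a_i^*a_j)\|_2^2=\int_X\sum_{s,s'}\Big|\frac1r\sum_ja_j(s)\overline{a_j(s')}\Big|^2p_t(s)p_t(s')\,d\mu(t).$$
The terms with $s=s'$ contribute $q_A(u)$. If $a_j=a^j$ for an injective Borel map $a:X\to\mathbb T$, the remaining contribution tends to $0$ as $r\to\infty$, by dominated convergence. Thus $\kappa(A,uAu^*)=q_A(u)>0$, and the general formula follows by conjugation.

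If $A\not\sim B$, then (F2) lets us choose $a_1,\dots,a_r$ successively so that all terms with $i\ne j$ are arbitrarily small. Hence $\kappa(A,B)\le1/r$ for all $r$. ∎

### 2.3. The fine topology

The *fine topology* on $\operatorname{Cartan}(M)$ is generated by the weak topology and the sets $\{A:\mathcal N(A)\cap O\ne\emptyset\}$, for $O\subset\mathcal U(M)$ open. It is second countable, and its open sets are Borel by (F3). Conjugation by a fixed unitary is a homeomorphism, and $u\mapsto uAu^*$ is continuous for each $A$.

**Lemma 2.2.** *We have $A_n\to A$ finely if and only if $\operatorname{dist}(a,A_n)\to0$ for all $a\in\mathcal U(A)$ and $\operatorname{dist}(v,\mathcal N(A_n))\to0$ for all $v\in\mathcal N(A)$.*

*Proof.* We only need to show that the first condition implies weak convergence. For $a\in\mathcal U(A)$ we have $E_{A_n}(a)\to a$. As $A_n$ is abelian, this gives $\|E_{A_n}(axa^*)-E_{A_n}(x)\|_2\to0$. Averaging over $a$ gives $\|E_{A_n}(E_A(x))-E_{A_n}(x)\|_2\to0$. Finally, $E_{A_n}(E_A(x))\to E_A(x)$. ∎

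By separability, every fine neighbourhood of $A$ therefore contains a set
$$\{B:\ \operatorname{dist}(a,B)<\eta\ \ (a\in F_1),\quad\operatorname{dist}(v,\mathcal N(B))<\eta\ \ (v\in F_2)\} \tag{2.3}$$
with $F_1\subset\mathcal U(A)$ and $F_2\subset\mathcal N(A)$ finite and $\eta>0$.

**Lemma 2.3.** *There are a Polish space $\Omega$ and a surjection $\pi:\Omega\to\operatorname{Cartan}(M)$ that is continuous for the weak topology and open for the fine topology.*

*Proof.* Fix a dense sequence $(x_j)$ in the unit ball of $M$. The map $A\mapsto(E_A(x_j))_j$ embeds the abelian unital von Neumann subalgebras in $L^2(M)^{\mathbb N}$. Its image is closed. Indeed, if $E_{A_n}$ converges pointwise, its limit is the expectation onto the abelian von Neumann algebra $\{x:\|x-E_{A_n}(x)\|_2\to0\}$.

Such an algebra $A$ is a masa if and only if, for all $j,k$, there are self-adjoint $h_1,\dots,h_r\in M$ with
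$$\Big\|\frac1r\sum_{l}e^{iE_A(h_l)}x_je^{-iE_A(h_l)}-E_A(x_j)\Big\|_2<\frac1k .$$
So the masas form a $G_\delta$ set.

Let $\Omega$ consist of the pairs $(A,(v_i)_{i\in\mathbb N})$ where $A$ is a masa, each $v_i$ lies in $\mathcal N(A)$, and the $v_i$ have dense linear span in $L^2(M)$. The second condition is closed and the third is $G_\delta$, so $\Omega$ is Polish. Let $\pi$ be the first projection.

A basic open subset of $\Omega$ is given by a weakly open condition on $A$ and finitely many conditions $v_i\in O_i$. Any finite list of normalizers of a Cartan subalgebra extends to a sequence with dense span. So the image of this set is given by the same condition on $A$ and the conditions $\mathcal N(A)\cap O_i\neq\emptyset$. It is finely open. ∎

Fix a countable base $(U_j)$ for the fine topology and a countable dense set $\mathcal D\subset\mathcal U(M)$.

## 3. Full factors

**Lemma 3.1.** *If $M$ is full, every $A\in\operatorname{Cartan}(M)$ has a fine neighbourhood containing no $B$ with $0.6<\kappa(A,B)<0.9$.*

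*Proof.* Otherwise there are unitaries $u_n$ such that $u_nAu_n^*\to A$ finely and $0.6<q_A(u_n)<0.9$.

Let $f(z)=z\max(2|z|^2-1,0)$, a Lipschitz function on the unit disc. For a unitary $u$, each row and each column of $\hat u$ has at most one entry of squared modulus greater than $1/2$. So $f\circ\hat u$ is the kernel of a contraction $T(u)\in M$. The map $T$ is Lipschitz for $\|\cdot\|_2$. Since $f$ commutes with rotations, $T(vuv')=vT(u)v'$ for $v,v'\in\mathcal N(A)$. Thus $\Phi(u)=uT(u)^*$ is Lipschitz and satisfies
$$\Phi(vuv')=v\Phi(u)v^*.$$

Let $v\in\mathcal N(A)$. Fine convergence provides $v_n\in\mathcal N(A)$ with $\|vu_n-u_nv_n\|_2\to0$. Applying $\Phi$ gives $\|v\Phi(u_n)v^*-\Phi(u_n)\|_2\to0$. So $(\Phi(u_n))$ is a central sequence. By fullness, $\|T(u_n)-\lambda_nu_n\|_2\to0$, where
$$\lambda_n=\tau(\Phi(u_n))=\int|\hat u_n|^2\max(2|\hat u_n|^2-1,0)\ \ge\ 2q_A(u_n)-1>0.2 .$$

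The kernel of $T(u_n)$ vanishes outside $S_n=\{|\hat u_n|^2>1/2\}$. Hence $\int_{S_n}|\hat u_n|^2\to1$. The set $S_n$ has measure at most $1$, since it meets each column at most once. By Cauchy–Schwarz,
$$q_A(u_n)\ge\Big(\int_{S_n}|\hat u_n|^2\Big)^2\to1,$$
a contradiction. ∎

**Proof of Theorem 1(1).** Let $k(A)$ be the least $k$ such that $U_k$ is a neighbourhood of $A$ as in Lemma 3.1. Put
$$H(A)=\{B\in U_{k(A)}:\kappa(A,B)>3/4\},\qquad \Psi(A)=\{j:U_j\cap H(A)\ne\emptyset\}.$$
Each quantifier over $B$ in the definitions of $k$ and $\Psi$ asks whether some $B$ in a given fine open set has $\kappa(A,B)$ in a given open subinterval of $(0,\infty)$. By Lemma 2.1 and (2.1), it suffices to test $B=uAu^*$ with $u\in\mathcal D$. So $k$ and $\Psi$ are Borel.

Suppose that $\Psi(A)=\Psi(A')$. Since $A'\in H(A')$, the algebra $A'$ lies in the fine closure of $H(A)$. Upper semicontinuity gives $\kappa(A,A')\ge3/4$, so $A\sim A'$.

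Next suppose that $A'=gAg^*$ with $\|g-1\|_2<1/40$, and that $k(A')=k(A)$. By Lemma 2.1 and (2.1), $|\kappa(A,B)-\kappa(A',B)|\le0.1$ for every $B$. The gap in Lemma 3.1 then gives $H(A)=H(A')$. Since $\mathcal U(M)$ is covered by countably many sets of diameter less than $1/40$, the map $\Psi$ takes countably many values on each class. Now apply (F4). ∎

## 4. A criterion for reducing $E_2$

Call $A\in\operatorname{Cartan}(M)$ *flexible* if there are $C>0$ and $\varepsilon_0\in(0,1)$ with the following property. For every $0<\varepsilon\le\varepsilon_0$, every finite $F\subset\mathcal U(M)$ and every fine neighbourhood $U$ of $A$, there is $w\in\mathcal U(M)$ such that $wAw^*\in U$ and
$$|\tau(xw)-\tau(x)|\le C\varepsilon,\qquad q_A(xw)\le(1-\varepsilon)q_A(x)+C\varepsilon^2\qquad(x\in F). \tag{4.1}$$

**Proposition 4.1.** *If $M$ has a flexible Cartan subalgebra $A$, then $E_2\le_B\ \sim_M$.*

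*Proof.* Put $\varepsilon_k=\varepsilon_0/k$ and fix a complete metric on $\Omega$. We construct unitaries $w_1,w_2,\dots$ and open sets $O_s\subset\Omega$ indexed by finite binary words. For a word $s$ of length $k$, write
$$W_s=w_1^{s_1}\cdots w_k^{s_k},\qquad A_s=W_sAW_s^*.$$
We require the following for all words $s,t$ of length $k$.

1. $A_s\in\pi(O_s)$, and $\kappa(\pi(\xi),\pi(\xi'))\le\kappa(A_s,A_t)+2^{-k}$ for all $\xi\in O_s$, $\xi'\in O_t$.
2. If $k\ge1$, then $\operatorname{diam}O_s\le2^{-k}$ and $\overline{O_s}\subset O_{s|k-1}$.
3. If $k\geq1$, then (4.1) holds for $w=w_k$, $\varepsilon=\varepsilon_k$ and $x=W_{s|k-1}^*W_{t|k-1}$.

Start with $O_\emptyset=\Omega$. Given level $k-1$, the set $\bigcap_{|s|=k-1}W_s^*\pi(O_s)W_s$ is a fine neighbourhood of $A$. Flexibility gives $w_k$ satisfying condition 3 and such that $A_s\in\pi(O_{s|k-1})$ for all $s$ of length $k$. Choose a point of $O_{s|k-1}$ over each $A_s$. By upper semicontinuity of $\kappa$, sufficiently small balls $O_s$ around these points satisfy conditions 1 and 2.

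For $\sigma\in\{0,1\}^{\mathbb N}$, let $A_\sigma$ be the image under $\pi$ of the unique point of $\bigcap_kO_{\sigma|k}$. Then $A_\sigma$ is Cartan and $A_{\sigma|k}\to A_\sigma$ weakly. The map $\sigma\mapsto A_\sigma$ is weakly continuous, hence Borel.

Fix $\sigma,\rho$. Put $\Delta=\{k:\sigma_k\ne\rho_k\}$ and
$$x_k=W_{\sigma|k}^*W_{\rho|k}=w_k^{-\sigma_k}x_{k-1}w_k^{\rho_k}.$$
Condition 1 and Lemma 2.1 give
$$\kappa(A_\sigma,A_\rho)=\lim_kq_A(x_k). \tag{4.2}$$

Suppose that $\sum_{k\in\Delta}\varepsilon_k=\infty$. Use condition 1 at level $k-1$ when $k\notin\Delta$. Use condition 3 when $k\in\Delta$, taking adjoints if $\sigma_k=1$. This yields
$$q_A(x_k)\le(1-\varepsilon_k1_\Delta(k))\,q_A(x_{k-1})+C\varepsilon_k^2+2^{1-k}.$$
Iterating from any index $l$, we get $\lim_k q_A(x_k)\le\sum_{k>l}(C\varepsilon_k^2+2^{1-k})$. So the limit is $0$, and $A_\sigma\not\sim A_\rho$.

Suppose that $\sum_{k\in\Delta}\varepsilon_k<\infty$. If $\sigma'$ agrees with $\sigma$ beyond the $l$-th coordinate, then $W_{\sigma'|l}W_{\sigma|l}^*$ conjugates $A_\sigma$ onto $A_{\sigma'}$. We may therefore assume that $C\sum_{k\in\Delta}\varepsilon_k\le1/2$. We have $\tau(x_k)=\tau(x_{k-1})$ for $k\notin\Delta$, and $|\tau(x_k)-\tau(x_{k-1})|\le C\varepsilon_k$ for $k\in\Delta$. Hence $|\tau(x_k)|\ge1/2$ for all $k$. By (2.1) and (4.2), $\kappa(A_\sigma,A_\rho)\ge1/16$. So $A_\sigma\sim A_\rho$. ∎

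## 5. Two sources of flexibility

**Proposition 5.1.** *If $A$ is Cartan and some central sequence $(x_n)$ satisfies $\|x_n-E_A(x_n)\|_2\not\to0$, then $A$ is flexible.*

*Proof.* The sequence $x_n-E_A(x_n)$ is central. Take real or imaginary parts, rescale, and pass to a subsequence. This gives a central sequence of self-adjoint contractions $h_n$ with $E_A(h_n)=0$ and $\|h_n\|_2^2\to\gamma\in(0,1]$.

Fix $0<t\le\sqrt\gamma/2$, and put
$$\varepsilon=\gamma t^2/4,\qquad w_n=e^{ith_n},\qquad a_n=E_A(w_n),\qquad r_n=w_n-a_n.$$
All three sequences are central. In particular, $w_nAw_n^*\to A$ finely, by Lemma 2.2. Taylor's formula gives
$$\|a_n-1\|\le t^2/2,\qquad\|r_n-ith_n\|\le t^2,\qquad\|r_n\|\le2t.$$
Thus $\liminf\|r_n\|_2\ge t\sqrt\gamma-t^2\ge\sqrt\varepsilon$, and
$$\limsup\tau(|a_n|^4)\le\limsup\|a_n\|_2^2\le1-\varepsilon. \tag{5.1}$$

Fix a unitary $x$. By (F1), $\limsup|\tau(xw_n)-\tau(x)|\le t^2/2=2\varepsilon/\gamma$.

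For $y\in M$ and $a\in\mathcal U(A)$ we have
$$E_A(yr_n)=E_A(ayr_na^*)=E_A(aya^*r_n)+o(1)$$
in $\|\cdot\|_2$. Averaging over $a$ and using $E_A(E_A(y)r_n)=0$, we get $\|E_A(yr_n)\|_2\to0$. So the $L^2$-bounded sequence $\widehat{xr_n}$ tends to $0$ in $L^2$ on the graph of each normalizer. It follows that $\int|\hat x|\,|\widehat{xr_n}|\to0$.

Since $|\widehat{xa_n}|\le|\hat x|\le 1$ and $|\widehat{xr_n}|\le1$, the cross terms in $(|\widehat{xa_n}|+|\widehat{xr_n}|)^4$ have integrals tending to $0$. By (2.1), (2.2) and (5.1),
$$\limsup q_A(xw_n)\le\limsup\big(q_A(xa_n)+q_A(xr_n)\big)\le(1-\varepsilon)q_A(x)+16t^4 .$$
Now $16t^4=256\varepsilon^2/\gamma^2$. Taking $w=w_n$ for large $n$ proves flexibility, with $C=257/\gamma^2$ and $\varepsilon_0=\gamma^2/16$. ∎

**Lemma 5.2.** *If $\sim_M$ is not smooth, there are $A\in\operatorname{Cartan}(M)$ and unitaries $u_n$ such that $u_nAu_n^*\to A$ finely and $q_A(xu_n)\to0$ for every $x\in\mathcal U(M)$.*

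*Proof.* The map $A\mapsto\{j:U_j\text{ meets the class of }A\}$ is constant on classes. It is Borel, since it suffices to test conjugates by elements of $\mathcal D$. It cannot be a complete invariant, so there are $A\not\sim B$ whose classes have the same fine closure.

Let $U$ be a fine open neighbourhood of $A$, and let $\delta>0$. The open set $U\cap\{B':\kappa(A,B')<\delta\}$ contains a conjugate of $B$. Hence it contains a conjugate of $A$. We thus obtain $u_n$ with $u_nAu_n^*\to A$ and $q_A(u_n)\to0$.

Since $q_A^{1/4}$ is an $\mathcal N(A)$-invariant norm, $q_A(xu_n)\to0$ for all $x$ in the $*$-algebra spanned by $\mathcal N(A)$. Kaplansky density and (2.1) finish the proof. ∎

**Proposition 5.3.** *If $M$ has property Gamma, every $A$ as in Lemma 5.2 is flexible.*

*Proof.* By Proposition 5.1, we may assume that every central sequence lies asymptotically in $A$. Fix $0<\varepsilon\le1/2$. By (F1) and functional calculus, there is a central sequence of projections $p_m\in A$ with $\tau(p_m)\to\varepsilon$.

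Fix a finite $F\subset\mathcal U(M)$ and a set $U$ of the form (2.3). Choose $u=u_n$ such that $uAu^*\in U$ and $q_A(xu)<\varepsilon$ for all $x\in F$. Write $u=e^{ih}$ with $h=h^*$, and put $w_m=\exp(ip_mhp_m)$. Centrality of $(p_m)$ gives
$$\|w_m-(1-p_m+up_m)\|_2\to0. \tag{5.2}$$

Let $x\in F$. By (5.2), $\limsup_m|\tau(xw_m)-\tau(x)|\le2\varepsilon$. The kernels of $x(1-p_m)$ and $xup_m$ have disjoint supports. So (2.1) and (2.2) give
$$\lim_mq_A(xw_m)=(1-\varepsilon)q_A(x)+\varepsilon q_A(xu)\le(1-\varepsilon)q_A(x)+\varepsilon^2 .$$
Thus (4.1) holds with $C=3$ for large $m$.

It remains to show that $w_mAw_m^*\in U$ for large $m$. For fixed $y,y'\in M$, (5.2) gives
$$\limsup_m\big\|w_m\big(y(1-p_m)+y'p_m\big)w_m^*-y\big\|_2\le\|uy'u^*-y\|_2. \tag{5.3}$$

If $y\in F_1$, choose $y'\in A$ making the right side less than $\eta$. Then $y(1-p_m)+y'p_m\in A$, as required.

If $y\in F_2$, choose $y'\in\mathcal N(A)$ making the right side less than $\eta$. The element $(1-p_m)y(1-p_m)+p_my'p_m$ is a partial isometry normalizing $A$, and the trace of its support tends to $1$. Extend it to $v_m\in\mathcal N(A)$. Then $\|v_m-y(1-p_m)-y'p_m\|_2\to0$. By (5.3), $\|w_mv_mw_m^*-y\|_2<\eta$ for large $m$. ∎

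**Proof of Theorem 1(2), (3).** Part (2) follows from Lemma 5.2 and Propositions 5.3 and 4.1. Part (3) follows from Propositions 5.1 and 4.1. The four equivalences follow from (1), (2) and the non-classifiability of $E_2$. ∎

**Proof of Corollary 2.** For a Cartan subalgebra $A\subset P$, the map $B\mapsto A\bar\otimes B$ reduces $\sim_N$ to $\sim_{P\bar\otimes N}$ [Sp, Proposition 5.5]. So the latter relation is not smooth. Apply Theorem 1 and (F1). ∎

## 6. Cartan subalgebras of the hyperfinite factor

We now prepare the proof of Theorem 3. Identify $I$ with $\mathbb N$, and put
$$m=n-1,\qquad d=5^m,\qquad R=\overline{\bigotimes_{k\geq1}}\,M_d(\mathbb C).$$
Let $R_k$ be the product of the first $k$ factors, and let $R^k=R_k'\cap R$. A bounded sequence $(x_j)$ in $R$ is central if and only if $\|x_j-E_{R^k}(x_j)\|_2\to0$ for every $k$.

**Lemma 6.1.** *Let $C,D\in\operatorname{Cartan}(R)$.*

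*(a) If $C\sim D$, then $\|E_C(x_j)-E_D(x_j)\|_2\to0$ for every central sequence $(x_j)$.*

*(b) If $C\not\sim D$, there is a central sequence of unitaries $c_j\in C$ with $\|E_D(c_j)\|_2\to0$.*

*Proof.* Part (a) follows from $E_{uCu^*}(x)=uE_C(u^*xu)u^*$ and the centrality of $(E_C(x_j))$.

For (b), by [CFW] the algebra $C$ is the diagonal in some decomposition of $R$ as an infinite tensor product of copies of $M_2(\mathbb C)$. Let $(e_{rs})$ be the matrix units of the first $j$ copies. For $c\in\mathcal U(C)$, the element $\sum_re_{r1}ce_{1r}$ is a unitary of $C$ commuting with these copies. By (F2), some element $c_j$ of this form has $\|E_D(c_j)\|_2<1/j$. ∎

A pmp action $\Lambda\curvearrowright(X,\mu)$ has *spectral gap* if there are a finite $S\subset\Lambda$ and $L>0$ such that
$$\iint\|\xi(x)-\xi(y)\|^2\,d\mu(x)\,d\mu(y)\le L\sum_{g\in S}\int\|\xi(gx)-\xi(x)\|^2\,d\mu(x) \tag{6.1}$$
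for all $\xi\in L^2(X)$. Summing over coordinates gives the same inequality for Hilbert space valued $\xi$.

**Proposition 6.2.** *Let $\Lambda\curvearrowright(X,\mu)$ have spectral gap. Let $x\mapsto C_x\in\operatorname{Cartan}(R)$ be measurable, with $C_{gx}\sim C_x$ almost everywhere for each $g\in\Lambda$. Then almost all $C_x$ lie in a single conjugacy class.*

*Proof.* For $C\in\operatorname{Cartan}(R)$, define a functional on the algebraic tensor product $R\odot R^{\rm op}$ by
$$\varphi_C(a\otimes b^{\rm op})=\tau(E_C(a)b).$$
It is the vector state of the Jones projection $e_C$ in the $R$-bimodule $L^2(\langle R,e_C\rangle,\operatorname{Tr})$. For $l>k$, let $\delta_{k,l}(C,D)$ be the norm of $\varphi_C-\varphi_D$ on the matrix algebra
$$\mathcal B_{k,l}=(R_l\cap R^k)\otimes(R_l\cap R^k)^{\rm op}.$$
These numbers increase with $l$. Their limit $\delta_k(C,D)\leq2$ decreases with $k$. We claim that
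$$C\sim D\iff\delta_k(C,D)\to0. \tag{6.2}$$

If $D=uCu^*$, then $\varphi_D$ is the vector state of $ue_Cu^*$ in the same bimodule. Choose $u_k\in\mathcal U(R_k)$ converging to $u$. The vector state of $u_ke_Cu_k^*$ agrees with $\varphi_C$ on every $\mathcal B_{k,l}$. Moreover,
$$\|ue_Cu^*-u_ke_Cu_k^*\|_{2,\operatorname{Tr}}\le2\|u-u_k\|_2 .$$
Hence $\delta_k(C,D)\le4\|u-u_k\|_2\to0$.

Conversely, every contraction $a\in R^k$ satisfies $\big|\|E_C(a)\|_2^2-\|E_D(a)\|_2^2\big|\le\delta_k(C,D)$. If $C\not\sim D$, Lemma 6.1(b) therefore gives $\delta_k(C,D)\ge1$ for all $k$. This proves (6.2).

Let $\xi_{k,l}(x)\in L^2(\mathcal B_{k,l})$ be the square root of the density matrix of $\varphi_{C_x}$ on $\mathcal B_{k,l}$. The Powers–Størmer inequalities give
$$\|\xi_{k,l}(x)-\xi_{k,l}(y)\|^2\le\delta_{k,l}(C_x,C_y)\le2\|\xi_{k,l}(x)-\xi_{k,l}(y)\| .$$
Apply (6.1) to $\xi_{k,l}$ and let $l\to\infty$. We obtain
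$$\iint\delta_k(C_x,C_y)^2\,d\mu(x)\,d\mu(y)\le4L\sum_{g\in S}\int\delta_k(C_{gx},C_x)\,d\mu(x).$$
The right side tends to $0$ by (6.2) and dominated convergence. Since $\delta_k$ decreases, (6.2) gives $C_x\sim C_y$ for almost every $(x,y)$. Fubini's theorem finishes the proof. ∎

Let $U,V\in M_d(\mathbb C)$ be the clock and shift unitaries, so that $U^d=V^d=1$ and $UV=e^{2\pi i/d}VU$. The monomials $U^rV^s$, for $(r,s)\in(\mathbb Z/d)^2$, form an orthonormal basis. For $0\le i\le m$, let $D_i$ be the algebra generated by $U^{5^i}$ and $V^{5^{m-i}}$. These are $n$ distinct masas of $M_d(\mathbb C)$.

For $z\in\{0,\dots,m\}^{\mathbb N}$, the algebra $D_z=\overline\bigotimes_kD_{z_k}$ is Cartan in $R$, and
$$D_z\sim D_{z'}\iff z=^*z'. \tag{6.3}$$
One direction holds because all masas of a matrix algebra are conjugate. For the other, note that if $i\ne j$, some monomial in $D_i$ is orthogonal to $D_j$. Infinitely many differences therefore give a central sequence of unitaries in $D_z$ orthogonal to $D_{z'}$, and Lemma 6.1(a) applies.

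Let $K_0\subset\operatorname{Aut}(M_d(\mathbb C))$ be the finite group generated by $\operatorname{Ad}U$, $\operatorname{Ad}V$ and the automorphisms
$$\theta_\lambda:\ U\mapsto U^\lambda,\quad V\mapsto V^{\lambda^{-1}}\qquad(\lambda\in(\mathbb Z/d)^\times).$$
The compact group $K=K_0^{\mathbb N}$ acts on $R$ and preserves each $D_z$.

Let $G=\bigoplus_k(\mathbb Z/d)^2$. For $v\in G$, let $u_v\in R$ be the corresponding tensor product of monomials. The $u_v$ form an orthonormal basis of $L^2(R)$. They are eigenvectors, with pairwise distinct characters, for the subgroup $\langle\operatorname{Ad}U,\operatorname{Ad}V\rangle^{\mathbb N}$ of $K$. In particular, $K$ fixes only the scalars.

**Proposition 6.3.** *If $C\in\operatorname{Cartan}(R)$ and $\alpha(C)\sim C$ for Haar almost every $\alpha\in K$, then $C\sim D_z$ for some $z$.*

*Proof.* The operator $T=\int_KE_{\alpha(C)}\,d\alpha$ is a positive contraction on $L^2(R)$ commuting with $K$. So $Tu_v=f(v)u_v$ for a function $f:G\to[0,1]$. This function is invariant under applying any $\theta_\lambda$ in any one coordinate.

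By Lemma 6.1(a) and dominated convergence,
$$\|E_C(x_j)-Tx_j\|_2\to0\quad\text{for every central sequence }(x_j). \tag{6.4}$$
Let $G^k\subset G$ consist of the elements vanishing in the first $k$ coordinates. Then (6.4) implies
$$\eta_k:=\sup_{v\in G^k}\|E_C(u_v)-f(v)u_v\|_2\longrightarrow0 .$$
Since $E_C$ is an orthogonal projection, $\operatorname{dist}(f(v),\{0,1\})\le\eta_k$ for $v\in G^k$.

Fix $l$ with $\eta_l<0.01$, and put $H=\{v\in G^l:f(v)>1/2\}$. Then
$$\|u_v-E_C(u_v)\|_2<0.02\ \ (v\in H),\qquad\|E_C(u_v)\|_2<0.02\ \ (v\in G^l\setminus H).$$
If $v,w\in H$, then $u_vu_w$ is within $0.04$ of $C$, so $v+w\in H$. As $G$ is torsion, $H$ is a subgroup. We also have $\|u_vu_w-u_wu_v\|_2<0.08$. For fixed $w\in H$, the scalars $u_vu_wu_v^*u_w^*$ with $v\in H$ thus form a subgroup of $\mathbb T$ lying within $0.08$ of $1$. That subgroup is trivial. So the unitaries $u_v$, $v\in H$, commute.

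Applying $\theta_{-1}$ in coordinate $k$ and subtracting shows that $H$ contains twice the $k$-th component of each of its elements. Since $d$ is odd, $H=\bigoplus_kH_k$ with $H_k\subset(\mathbb Z/d)^2$. If $(r,s)\in H_k$, then applying $\theta_2$ gives
$$(3r,0)=2(2r,2^{-1}s)-(r,s)\in H_k.$$
As $3$ is invertible modulo $d$, it follows that $H_k=5^i(\mathbb Z/d)\times5^j(\mathbb Z/d)$ for some $0\le i,j\le m$. Commutativity forces $i+j\ge m$. Put $z_k=i$. Then $u_v\in D_z$ for all $v\in H$.

Let $e$ be the orthogonal projection onto the closed span of $\{u_v:v\in H\}$. For $k\ge l$, the restriction of $T-e$ to $L^2(R^k)$ has norm at most $\eta_k$. By (6.4), every central sequence $(c_j)$ in $C$ therefore satisfies $\|c_j-ec_j\|_2\to0$. So it lies asymptotically in $D_z$. Lemma 6.1(b) gives $C\sim D_z$. ∎

## 7. Proof of Theorem 3

Each $\varsigma\in\Sigma$ permutes the tensor factors of $R$. Let $\nu$ be the probability measure on $\operatorname{Aut}(R)$ obtained by averaging the Haar measure of $K$ and the point masses at these permutation automorphisms.

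Let $\Gamma=\mathbb F_3=\langle a,b,c\rangle$ act on $X=[0,1]^\Gamma$ by the Bernoulli shift. This action is essentially free and ergodic. Its restriction to $\langle a,b\rangle$ has spectral gap, because the representation on $L^2(X)\ominus\mathbb C$ is a multiple of the regular representation.

Choose a Borel map $\beta:X\to\operatorname{Aut}(R)$ with distribution $\nu$. Since $\Gamma$ is free, there is a cocycle $\omega:\Gamma\times X\to\operatorname{Aut}(R)$ with
$$\omega(a,x)=\omega(b,x)=\mathrm{id},\qquad\omega(c,x)=\beta(x).$$
Put $Z=L^\infty(X)$ and $Q=Z\bar\otimes R$. Let $\Gamma$ act on $Q$ by $(g\cdot f)(gx)=\omega(g,x)(f(x))$, and define
$$M=Q\rtimes\Gamma .$$
Denote the canonical unitaries by $u_g$. Freeness gives $Z'\cap M=Q$ and $Q'\cap M=Z$. By ergodicity, $M$ is a II₁ factor.

**Step 1: $M$ is full.** Let $(x_j)$ be central. The vectors $g\mapsto\|E_Q(x_ju_g^*)\|_2$ in $\ell^2(\Gamma)$ are asymptotically invariant under conjugation. Since $\Gamma$ is not inner amenable, $\|x_j-E_Q(x_j)\|_2\to0$. By (6.1) for $\langle a,b\rangle$, we get $\|x_j-1\otimes y_j\|_2\to0$ for a bounded sequence $y_j\in R$.

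Asymptotic commutation with $u_c$ now gives $\int\|\alpha(y_j)-y_j\|_2^2\,d\nu(\alpha)\to0$. Since $\int_K\alpha(y)\,d\alpha=\tau(y)$, we conclude that $\|y_j-\tau(y_j)\|_2\to0$.

**Step 2: every Cartan subalgebra $A\subset M$ has a unitary conjugate containing $Z$.** We use three known results, in which $\prec$ denotes Popa's intertwining.

- Every Cartan subalgebra of a tracial crossed product $Q\rtimes\mathbb F_3$ satisfies $A\prec Q$ [PV, Theorem 1.6].
- If $A\prec_MQ$, then $Q'\cap M\prec_MA'\cap M$ [Va, Lemma 3.5].
- In a finite von Neumann algebra, every projection is equivalent to a projection in any given masa [Kad].

The first two give $Z\prec_MA$. So there are projections $e\in Z$ and $p\in A$, a unital normal homomorphism $\psi:Ze\to Ap$, and a nonzero partial isometry $v_0\in eMp$ with $fv_0=v_0\psi(f)$ for $f\in Ze$. The projection $v_0^*v_0$ lies in $\psi(Ze)'\cap pMp$, which contains $Ap$ as a masa. After multiplying $v_0$ on the right by a partial isometry of that algebra, we may assume that $v_0^*v_0\in A$. Then $v_0$ belongs to
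$$\mathcal V=\{v\in M\text{ a partial isometry}:\ vv^*\in Q,\ v^*Zv\subset A\}.$$

For $v\in\mathcal V$, the algebra $vAv^*$ is a masa of $vv^*Mvv^*$ containing $Zvv^*$. It is therefore a masa of $vv^*Qvv^*$. In particular, $\mathcal V$ is stable under right multiplication by projections of $A$. It is also stable under right multiplication by $\mathcal N(A)$, and under left multiplication by $\mathcal U(Q)$ and the $u_g$. Finally, it is stable under sums with mutually orthogonal left supports and mutually orthogonal right supports.

Let $v$ be the sum of a maximal such family of nonzero elements of $\mathcal V$, and suppose that $v$ is not unitary. Then $1-vv^*$ and $1-v^*v$ are both nonzero. We modify $v_0$ in three stages.

1. By ergodicity, after replacing $v_0$ by some $u_gv_0$, the central supports in $Q$ of $v_0v_0^*$ and $1-vv^*$ are not orthogonal.
2. Some nonzero subprojection of $v_0v_0^*$ is then subequivalent in $Q$ to $1-vv^*$. It can be chosen in the masa $v_0Av_0^*$. Cutting $v_0$ on the right by a projection of $A$ and multiplying on the left by a unitary of $Q$, we arrange that $0\neq v_0v_0^*\le1-vv^*$.
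3. Since $\mathcal N(A)$ generates the factor $M$, there is $w\in\mathcal N(A)$ with $v_0w(1-v^*v)\ne0$.

This last element lies in $\mathcal V$ and contradicts maximality. So $v$ is unitary, and $Z\subset vAv^*$.

**Step 3: comparison of fibres.** A Cartan subalgebra $A$ of $M$ containing $Z$ lies in $Q$. It is Cartan in $Q$ by [Dye]. By [Sp, Lemma 2.2], $A=\int^\oplus A_x\,d\mu(x)$ for a measurable field of Cartan subalgebras of $R$. We claim that two such subalgebras satisfy
$$A\sim_MB\iff A_x\sim_RB_x\text{ for almost every }x. \tag{7.1}$$

Measurable fields of Cartan subalgebras of $R$ that are conjugate almost everywhere have direct integrals conjugate by a unitary of $Q$ [Sp, Lemma 2.1]. This proves one direction.

Conversely, suppose that $A\sim_MB$. The unitaries $w$ with $wAw^*=B$ form a coset of $\mathcal N(A)$. Choose a sequence $(w_j)$ of them with dense linear span. The elements $E_Q(w_j)$ span a dense subspace of $L^2(Q)$. So for almost every $x$ there is $j$ such that $y=E_Q(w_j)(x)\ne0$.

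Let $\mathcal G\subset\mathcal U(A)$ be a countable group generating $A$. For almost every $x$, its values at $x$ form a group generating $A_x$. For $h\in\mathcal G$ we have $E_Q(w_j)h=(w_jhw_j^*)E_Q(w_j)$. Outside a single null set, this gives $yh(x)\in\mathcal U(B_x)y$. Hence
$$\|E_{B_x}(yh(x)y^*)\|_2=\|E_{B_x}(yy^*)\|_2>0\qquad(h\in\mathcal G).$$
By (F2), $A_x\sim B_x$. This proves (7.1).

**Step 4: the list of Cartan subalgebras.** For $z\in Y$, put $A_z=Z\bar\otimes D_z$. This depends on $z$ in a Borel way, and it is a masa of $M$ because $Z'\cap M=Q$. The algebra $\mathcal N(A_z)''$ contains $Q$, $u_a$ and $u_b$.

By (6.3) and the definition of $Y$, we have $\beta(x)(D_z)\sim D_z$ for almost every $x$. So [Sp, Lemma 2.1] gives $w\in\mathcal U(Q)$ such that $wu_c$ normalizes $A_z$. Thus $A_z$ is Cartan in $M$. By (7.1) and (6.3), $A_z\sim A_{z'}$ if and only if $z=^*z'$.

Now let $A$ be any Cartan subalgebra of $M$. By Step 2, we may assume that $Z\subset A$. Applying (7.1) to $A$ and $u_gAu_g^*$ gives
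$$A_{gx}\sim\omega(g,x)(A_x)\quad\text{for almost every }x.$$
For $g\in\langle a,b\rangle$ the cocycle is trivial. So Proposition 6.2 gives $C\in\operatorname{Cartan}(R)$ with $A_x\sim C$ almost everywhere.

Taking $g=c$, we find that $\alpha(C)\sim C$ for $\nu$-almost every $\alpha$. Proposition 6.3 gives $C\sim D_z$ for some $z$. The point masses of $\nu$, together with (6.3), give $z\in Y$. By (7.1), $A\sim A_z$.

Finally, $\{(A,z):A\sim A_z\}$ is Borel, and its section over each $A$ is countable and nonempty. The Lusin–Novikov theorem gives a Borel reduction of $\sim_M$ to $(Y,=^*)$.

**Step 5: the four examples.** Let $\varsigma_1=(1\,2)(3\,4)\cdots$ and $\varsigma_2=(2\,3)(4\,5)\cdots$.

- Take $I=\mathbb N$ and $\Sigma=\{\varsigma_1,\varsigma_2\}$. Then $Y$ consists of the eventually constant sequences, so there are exactly $n$ classes.
- Take $I=\mathbb F_2$, with $\Sigma$ the right translations by the two generators. Then $Y$ consists of the functions that change value across only finitely many edges of the Cayley tree. This set is countable. It has infinitely many classes because the tree has infinitely many ends.
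- Take $I=\mathbb N\times\mathbb N$, with $\varsigma_1,\varsigma_2$ acting on the second coordinate. Each $z\in Y$ is a finite modification of a unique function of the first coordinate, and every such function occurs. So the relation is bireducible with equality on $\mathbb R$.
- Take $n=2$, $I=\mathbb N$ and $\Sigma=\emptyset$. The relation is $E_0$.

This proves Theorem 3. ∎

We do not know whether every countable Borel equivalence relation is bireducible with $\sim_M$ for some full factor $M$.
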